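# Grazing spherical shells and non-uniqueness for the Vlasov–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of the three-dimensional Vlasov–Poisson system, with no external force, are not determined by their initial data. This happens for both signs of the interaction. Our solutions are spherically symmetric and compactly supported, they conserve energy, and their densities lie in $L^q$ for any prescribed finite $q$. They consist of infinitely many thin shells, each of which grazes the next. Newton's theorem makes a shell insensitive to its neighbours unless they actually cross it. A single crossing can then be transmitted from arbitrarily small scales to scale one in finite time.

## 1. Introduction

Consider the Vlasov–Poisson system
$$
\partial_t f+v\cdot\nabla_x f+E\cdot\nabla_v f=0,\qquad E=\gamma\,\frac{x}{|x|^3}*\rho,\qquad \rho=\int f\,dv, \tag{1}
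$$
for a distribution of particles $f(t,x,v)\ge0$, with $x,v\in\mathbb R^3$. The attractive case $\gamma=-1$ describes a galaxy, and the repulsive case $\gamma=1$ a plasma.

Smooth compactly supported data have unique global solutions ([Pf], [LP], and earlier [Ba] under spherical symmetry). Weak solutions exist for much rougher data of finite energy. Arsenev [Ar] treated data in $L^1\cap L^\infty$. Horst and Hunze [HH] treated data in $L^1\cap L^p$ with $p>(12+3\sqrt5)/11\approx1.70$. Renormalized solutions exist under still weaker assumptions ([DL1], [ACF]).

Whether weak solutions are unique is an old question. Loeper [Lo] proved uniqueness among solutions with bounded density $\rho$, even when $f$ is only a measure. Densities with logarithmic singularities were later admitted in [Mi], [HM] and [CISS]. In the opposite direction there are one-dimensional examples with measure data [MMZ], and a recent result of Iacobelli [Ia] for the one-dimensional equation with a forcing term. We know of no earlier example for the unforced system with $f$ a function. Our main result provides one.

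**Theorem.** *Let $q<\infty$. Let $1\le p<2$ if $\gamma=-1$, and $1\le p<3/2$ if $\gamma=1$. Then there are $T>0$ and two non-negative, spherically symmetric distributional solutions of (1) on $[0,T]$, with the same initial datum and the following properties.*

1. *Both have compact support, belong to $C([0,T];L^p(\mathbb R^6))$, and conserve the energy and the $L^p$ norm.*
2. *Both densities belong to $L^\infty(0,T;L^q(\mathbb R^3))$.*
3. *They do not coincide on any interval $[0,t]$ with $t>0$.*

For $q>3$ the fields are Hölder continuous of order $1-3/q$, so the product $Ef$ needs no interpretation. Two consequences are immediate.

**Corollary 1.** *For either sign of $\gamma$, Loeper's condition $\rho\in L^\infty_tL^\infty_x$ cannot be replaced by $\rho\in L^\infty_tL^q_x$ for any finite $q$.*

**Corollary 2.** *In the attractive case, uniqueness fails for finite energy data in $L^1\cap L^p$, for every $p<2$. This includes part of the range of Horst and Hunze.*

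The case of bounded $f$ is not settled here; see Section 7.

The difficulty is to make a very light piece of matter decide the fate of a heavier one, infinitely many times in a row, without losing control of either. We rely on Newton's theorem on shells, which can be seen as a special case of the identity at the heart of the paper of Mateu, Orobitg and Verdera [MOV]. If $\mathcal T$ is an even homogeneous Calderón–Zygmund operator, then
$$
\mathcal T(\chi_B)\,\chi_B=0\qquad\text{for every ball }B. \tag{2}
$$
In [MOV] this identity leads to estimates which survive when interfaces touch. For the gradient of the Coulomb field it is equivalent to Newton's theorem, which allows us to bring a heavy shell arbitrarily close to a light one inside it with no effect whatever. The interaction switches on only when the shells cross, and near a tangency it grows like the square root of the depth of the crossing. This square root is the source of non-uniqueness.

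The general scheme, in which a disturbance climbs through infinitely many scales in finite time, is not new. It appears for hard balls in [PL]. Cascades have recently given non-uniqueness for the unforced planar Euler equations, in the work of Choi [Ch] and of Hou, Qin, Song and Zhang [HQSZ]; see also Coiculescu [Co]. Those constructions use unstable vortex configurations, whereas ours needs no spectral instability. Thin shells were used in [BCP] to produce large densities. Our Main Lemma is in the spirit of the localization estimates for vortices in [MP], and Lemma 6 is akin to the one-dimensional stability estimates of [Ha].

Section 2 describes the plan. Sections 3 and 4 deal with the attractive case, and Section 5 with the repulsive case. The proof is completed in Section 6.

## 2. Sketch of the proof

We may assume that $p>1$ and $q>3$. Write $r=|x|$, $u=x\cdot v/r$ and $\ell=|x\wedge v|^2$. A spherically symmetric distribution is a function of $(r,u,\ell)$, and
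$$
dx\,dv=4\pi^2\,dr\,du\,d\ell,\qquad \rho=\frac{\pi}{r^2}\iint f\,du\,d\ell .
$$

**Lemma 1.** *If $\rho$ is radial and $M(t,r)$ is the mass in $\{|x|<r\}$, then $E=\gamma M(t,|x|)\,x/|x|^3$. Hence $\ell$ is constant along trajectories, and*
$$
\ddot r=\frac{\ell}{r^3}+\gamma\,\frac{M(t,r)}{r^2}. \tag{3}
$$

*Proof.* Let $B$ be a ball centred at $0$. The gradient of $|x|^{-3}x*\chi_B$ is $\frac{4\pi}{3}\chi_B\,\mathrm{Id}+\mathcal T\chi_B$, where $\mathcal T$ has the even kernel $|x|^{-3}\mathrm{Id}-3|x|^{-5}x\otimes x$. By (2), this field equals $\frac{4\pi}{3}x$ in $B$, whatever the radius. Outside $B$ it equals $|B|\,x/|x|^3$, by the mean value property. A radial density is a superposition of characteristic functions of such balls. ∎

The initial datum will be a sum $\sum_{k\ge0}f_k^0$ of smooth, non-negative, spherically symmetric functions with compact support in $\{x\neq0\}$. We call them *shells*. Shell $k$ has mass $m_k$ and initially surrounds shell $k+1$. Set $M_k=\sum_{j\ge k}m_j$. The shell has its own time scale $t_k=t_0\tau^k$, where $\tau=1/4$. It grazes shell $k+1$ at time $t_{k+1}$ and shell $k-1$ at time $t_k$.

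We work with *truncated systems*. These keep the shells $0,\dots,K$ and replace the rest by a fixed mass $M_{K+1}$ at the origin. We also allow a force $-\gamma\, m_{K+1}Q(t)\,x/|x|^3$ acting on shell $K$ alone, where $Q$ is smooth and $0\le Q\le1$. The added terms are smooth away from the origin. So the usual iteration (see [Ba]) gives a unique classical, spherically symmetric solution, which continues as long as its support stays in a compact subset of $\{x\ne0\}$.

For a particle of shell $k$ at radius $r$, define:

- $P$, the fraction of shell $k$ inside the radius $r$;
- $Q_{\rm in}$, the fraction of shell $k+1$ outside it;
- $Q_{\rm out}$, the fraction of shell $k-1$ inside it.

We put $Q_{\rm out}=0$ for $k=0$ and $Q_{\rm in}=Q(t)$ for $k=K$. As long as non-consecutive shells have not met, the particle obeys (3) with
$$
M=M_{k+1}+m_kP-m_{k+1}Q_{\rm in}+m_{k-1}Q_{\rm out}. \tag{4}
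$$

Here is the mechanism, described informally. In the natural units of a shell, the masses are of order $\eta\ll1$ and the relative acceleration of neighbouring shells is of order one. A grazing crossing of depth $\xi$ lasts a time of order $\sqrt\xi$. By (4) it displaces the outer shell by about $\eta\sqrt\xi$, which is much larger than $\xi$ when $\xi\ll\eta^2$. This displacement decides whether the next encounter is a crossing or a miss.

The obstacle is that the force of a shell on itself could spread it over a distance $\eta$, far more than the displacement. In the attractive case we show that this force in fact holds the shell together. In the repulsive case we cancel it with the centrifugal force.

For each sign we shall establish the following facts on a fixed interval $[0,T]$. Here $\rho_k$ is the density of shell $k$.

**(A)** Shell $k$ stays in a compact subset of $\{x\neq0\}$ independent of $K$. All shells stay in one ball of $\mathbb R^6$. Different shells occupy disjoint intervals of values of $\ell$.

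**(B)** $\sum_k\|f_k^0\|_p<\infty$ and $\sum_k\sup_{K,t}\|\rho_k(t)\|_q<\infty$.

**(C)** There are two sequences of truncated systems, with $K\to\infty$, such that for each $k$ the mean radii of shell $k$ at time $t_k/2$ in the two sequences stay a positive distance apart.

The Theorem then follows by compactness. The letters $c$ and $C$ denote positive constants which are independent of $k$, $K$ and $\eta$, except in the proofs of (B). We always take $\eta$ small in terms of these constants. Brackets $\langle\cdot\rangle$ denote the average over a shell with respect to mass.

## 3. The Main Lemma

In this section and the next, $\gamma=-1$, $t_0=1$ and $T=2$. Put $\lambda=\nu\tau$ and $\mu=\nu^2\lambda$, where $\nu\in(0,1/4)$ is so small that
$$
\nu^{6-3p}\tau^{3-2p}<1,\qquad \mu\,\tau^{2-2q}<1. \tag{5}
$$
The *units of shell $k$* are $\tau^k$ for time, $\lambda^k$ for length and $\mu^k$ for mass. Equation (3) has the same form in all these units. We take $m_k=\eta\mu^k$.

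The quadratic polynomial
$$
S(t)=\sum_{j\ge0}\nu^{2j}(t-\tau^{j+1})^2
$$
is positive, is comparable to $(1+t)^2$ for $t\ge0$, and satisfies
$$
S(t)-\lambda^2S(t/\tau)=(t-\tau)^2,\qquad S'(\tau)>0. \tag{6}
$$
We can write $S=|X|^2$, where $X(t)$ is a uniform rectilinear motion. Thus $\sqrt S$ solves $\ddot R=\ell_*/R^3$ for some $\ell_*>0$. We first correct this orbit for the mean force felt by a shell.

**Lemma 2.** *There are $\ell_0=\ell_*+O(\eta)$ and a solution $R$ of*
$$
\ddot R=A(R),\qquad A(r)=\frac{\ell_0}{r^3}-\Big(\frac12+\frac{\mu}{1-\mu}\Big)\frac{\eta}{r^2},
$$
*whose initial data are within $O(\eta)$ of those of $\sqrt S$, such that $G(t)=R(t)-\lambda R(t/\tau)$ satisfies*
$$
c\big(\eta^{5/2}+(t-\tau)^2\big)\le G(t)\le C\big(\eta^{5/2}+(t-\tau)^2\big),\qquad 0\le t\le 2. \tag{7}
$$

*Proof.* Take for $R(0)$, $\dot R(0)$ and $\ell_0$ the values belonging to the free orbit $\sqrt{S+b_1t+b_0}$. When $\eta=0$, (6) gives
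$$
\big(R(t)+\lambda R(t/\tau)\big)\,G(t)=(t-\tau)^2+b_1(1-\lambda^2/\tau)\,t+b_0(1-\lambda^2).
$$
So at $\eta=b_0=b_1=0$ the map $(b_0,b_1)\mapsto(G(\tau),G'(\tau))$ vanishes and has invertible differential. By the implicit function theorem there are $b_0,b_1=O(\eta)$ with $G(\tau)=\eta^{5/2}$ and $G'(\tau)=0$.

In $C^2[0,2]$, the function $G$ is within $O(\eta)$ of one which is positive off $\tau$ and has a non-degenerate minimum at $\tau$. This gives (7). ∎

Set $\delta=\eta^4$. Let $f_0^0$ have mass $\eta$ and be supported where $(r,u,\ell)$ is within $\delta$ of $(R(0),\dot R(0),\ell_0)$. The other shells are copies of it in their own units:
$$
f_k^0(x,v)=\mu^k(\lambda\nu)^{-3k}f_0^0(x/\lambda^k,v/\nu^k).
$$
The function $Q$ will be supported in $|t-\tau|\le\sqrt\eta$, in the units of shell $K$.

**Lemma 3.** *The truncated systems have global solutions. In the units of shell $k$, its particles satisfy*
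$$
\big|r-\sqrt{S(t)}\big|\le C\eta(1+t),\qquad |v|\le C. \tag{8}
$$
*Non-consecutive shells never meet. There is an interval $I=\{|t-\tau|\le C\sqrt\eta\}$ such that $Q_{\rm in}=0$ for $t\notin I$ and $Q_{\rm out}=0$ for $t\notin I'=I/\tau$.*

*Proof.* Suppose that, up to some time, every shell satisfies $|r-\sqrt S|\le\sqrt\eta\,(1+t)$ in its own units. Use the units of shell $k$. Since $\lambda<\tau$, the corresponding errors for the inner shells are also at most $\sqrt\eta\,(1+t)$. For $j\ge2$, (6) yields
$$
S(t)-\lambda^{2j}S(t/\tau^j)\ge(t-\tau)^2+\nu^2(t-\tau^2)^2\ge c(1+t)^2 .
$$
Hence non-consecutive shells are apart, and (4) gives $|\ddot x|\le C\eta(1+t)^{-2}$. It follows that
$$
|v(t)-v(0)|\le C\eta,\qquad |x(t)-x(0)-tv(0)|\le C\eta t.
$$
Since $|x(0)+tv(0)|^2=S(t)+O(\eta)(1+t)^2$, we obtain (8). This improves the assumed bound, so (8) holds for all time by continuity.

By (6) and (8), shells $k$ and $k+1$ can meet only when $(t-\tau)^2\le C\eta(1+t)^2$. This gives the interval $I$. ∎

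Property (A) follows. For (B), now with constants depending on $\eta$, we have
$$
\|f_k^0\|_p^p=C\big(\nu^{6-3p}\tau^{3-2p}\big)^k,\qquad \|\rho_k\|_\infty\le C\nu^{3k}\|f_k^0\|_\infty\le C\tau^{-2k}.
$$
Thus $\|\rho_k\|_q^q\le m_k\|\rho_k\|_\infty^{q-1}\le C(\mu\tau^{2-2q})^k$, and (5) gives (B).

We measure the encounter of shells $k$ and $k+1$ by the *crossing time*
$$
\Theta_k=\int_I\langle Q_{\rm in}\rangle\,dt,
$$
computed for shell $k$ in its own units. Put $\Theta_{-1}=0$. By Fubini's theorem, $\int\langle Q_{\rm out}\rangle\,dt=\Theta_{k-1}/\tau$.

The next lemma says that a crossing displaces a shell much more than it deforms it.

**Main Lemma.** *In the units of shell $k$ there is a function $\Delta_k$ on $[1/2,2]$, with*
$$
c\,\eta\,\Theta_k\le\Delta_k\le C\eta\,\Theta_k,
$$
*such that*
$$
\begin{aligned}
\langle|r-R|\rangle&\le C(\delta+\eta^{3/2}\Theta_k), && t\in I,\\
\langle|r-R-\Delta_k|\rangle&\le C(\delta+\eta^{3/2}\Theta_k), && t=1/2,\\
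\langle|r-R-\Delta_k|\rangle&\le C\big(\delta+\eta^{3/2}(\Theta_k+\Theta_{k-1})\big), && t\in I'.
\end{aligned}
$$

*Proof.* For $0\le t\le2$ all the radii in the shell are comparable to $1$. By (3) and (4),
$$
\ddot r=A(r)-\eta\,\frac{P-\frac12}{r^2}+F+O(\delta),\qquad F=\frac{\eta}{r^2}\big(\mu Q_{\rm in}-\mu^{-1}Q_{\rm out}\big). \tag{9}
$$
Write $\bar r=\langle r\rangle$ and $y=r-\bar r$. Let $W$ be the mean of $|r-r'|$ over pairs of particles of the shell. Then $\langle|y|\rangle\le W$. The radii have a continuous distribution, so $\langle P-\frac12\rangle=0$ and
$$
\dot W=2\langle\dot r\,(2P-1)\rangle=4\langle\dot y\,(P-\tfrac12)\rangle. \tag{10}
$$

We first estimate the width of the shell. Consider its internal energy
$$
H=\frac12\langle y^2+\dot y^2\rangle+\frac{\eta W}{4\bar r^2}.
$$
Multiply (9) by $\dot y$ and average. Since $\langle\dot y\rangle=0$, the term with $A$ equals $\langle\dot y\,(A(r)-A(\bar r))\rangle=O(H)$. In the next term, replacing $r^{-2}$ by $\bar r^{-2}$ costs $O(H)$, and by (10) what remains is $-\eta\dot W/(4\bar r^2)$. The attractive sign makes this cancel the corresponding term of $\dot H$. Therefore
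$$
\dot H\le CH+C\big(\delta+\langle F^2\rangle^{1/2}\big)H^{1/2},\qquad H(0)\le C\eta\delta .
$$

Let $\vartheta(t)$ equal $\Theta_k$ before the interval $I'$ and $\Theta_k+\Theta_{k-1}$ from its beginning on. We have $\langle F^2\rangle\le C\eta^2\langle Q_{\rm in}+Q_{\rm out}\rangle$, and $F$ vanishes outside two time intervals of length $C\sqrt\eta$. By the Cauchy–Schwarz inequality,
$$
\Big(\int_0^t\langle F^2\rangle^{1/2}\Big)^2\le C\eta^{5/2}\vartheta(t).
$$
Gronwall's inequality now gives $H\le C\eta\,\varepsilon$, where $\varepsilon(t)=\delta+\eta^{3/2}\vartheta(t)$. Hence
$$
\langle|y|\rangle\le W\le C\varepsilon. \tag{11}
$$

Next we locate the centre of the shell. Average (9) and use (11). The function $z=\bar r-R$ satisfies
$$
\ddot z=\omega(t)z+\langle F\rangle+O(\varepsilon),\qquad |z(0)|+|\dot z(0)|\le2\delta,
$$
where $\omega=\int_0^1A'(R+\sigma z)\,d\sigma$. By (8), $\omega=-3\ell_*/S^2+O(\eta)$.

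Let $J(t,s)$ solve $\partial_t^2J=\omega J$, with $J(s,s)=0$ and $\partial_tJ(s,s)=1$. Then
$$
z(t)=\int_0^tJ(t,s)\langle F\rangle(s)\,ds+O(\varepsilon(t)). \tag{12}
$$
Up to an error $O(\eta)$, $J$ is the response of the free orbit $|X|$ to a radial impulse at time $s$. Such an impulse preserves $\ell$, and the response is
$$
(t-s)\,\frac{X(t)\cdot X(s)}{|X(t)|\,|X(s)|}.
$$
By (6), $X(t)\cdot X(\tau)=S(\tau)+\frac12(t-\tau)S'(\tau)>0$ for $t\ge\tau$. So $c\le J(t,s)\le C$ when $s\in I$ and $1/2\le t\le2$. Define
$$
\Delta_k(t)=\eta\mu\int_IJ(t,s)\,\langle r^{-2}Q_{\rm in}\rangle(s)\,ds,
$$
which has the stated size.

Finally, if $s$ and $t$ are both in $I$, or both in $I'$, then $|J(t,s)|\le C\sqrt\eta$. That part of the integral in (12) is thus $O(\varepsilon)$. The three estimates follow from (11) and (12). ∎

## 4. From one shell to the next

**Lemma 4.** *Let $0\le k<K$.*

*(a) If $\Theta_{k+1}\le\eta^{7/4}$, then $\Theta_k\le\eta^{7/4}$.*

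*(b) If $\Theta_{k+1}\ge\eta^{5/4}$, then $\Theta_k\ge\eta^{5/4}$.*

*Proof.* Choose independently at random a particle of shell $k$ and a particle of shell $k+1$. Call their radii $r$ and $r^*$, in the units of shell $k$. Then
$$
\Theta_k=\int_I\mathbb P(r<r^*)\,dt.
$$
Apply the Main Lemma to both shells. For $t\in I$ we get
$$
r-r^*=G(t)-\lambda\Delta_{k+1}(t/\tau)+Z,\qquad \mathbb E|Z|\le C\big(\eta^4+\eta^{3/2}(\Theta_k+\Theta_{k+1})\big).
$$

(a) Here $\lambda\Delta_{k+1}\le C\eta^{11/4}\le G/2$. So $r<r^*$ forces $|Z|\ge G/2$. By Markov's inequality and (7),
$$
\Theta_k\le C\big(\eta^{13/4}+\eta^{3/2}\Theta_k\big)\int_{\mathbb R}\frac{dt}{\eta^{5/2}+(t-\tau)^2}\le C\eta^2+C\eta^{1/4}\Theta_k .
$$
Hence $\Theta_k\le C\eta^2\le\eta^{7/4}$.

(b) Suppose that $\Theta_k<\eta^{5/4}$. Then $\mathbb E|Z|\le C\eta^{3/2}\Theta_{k+1}$, while
$$
\lambda\Delta_{k+1}\ge c\,\eta\,\Theta_{k+1}\ge c\,\eta^{9/4}.
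$$
By (7), $G\le\frac12\lambda\Delta_{k+1}$ on an interval of length $c\,\eta^{9/8}$ centred at $\tau$. On that interval Markov's inequality gives $\mathbb P(r\ge r^*)\le C\sqrt\eta\le1/2$. Thus $\Theta_k\ge c\,\eta^{9/8}>\eta^{5/4}$, a contradiction. ∎

We can now prove (C). In the first sequence of truncated systems take $Q=0$. In the second choose $Q$ with $\Theta_K=\int Q\,dt=\eta$.

By Lemma 4, $\Theta_k\le\eta^{7/4}$ for all $k\le K$ in the first sequence, and $\Theta_k\ge\eta^{5/4}$ for all $k\le K$ in the second. At time $1/2$, in the units of shell $k$, the Main Lemma gives
$$
\langle r\rangle-R\le C\eta^{11/4}\quad\text{in the first},\qquad \langle r\rangle-R\ge c\,\eta^{9/4}\quad\text{in the second}.
$$
This is (C).

## 5. The repulsive case

Now $\gamma=1$, and a shell no longer binds itself. We place all the shells near the sphere $r=1$. Within each shell we give less angular momentum to the outer particles, so that the centrifugal force compensates the self-repulsion.

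Choose $\mu\in(0,1/4)$ so small that
$$
\mu^{3-2p}\tau^{3-3p}<1,\qquad \mu\,\tau^{3-3q}<1, \tag{13}
$$
and set
$$
g_k=\mu^{k+1},\quad m_k=\eta g_k,\quad d_k=g_kt_k^2,\quad \Gamma=\eta^{5/2},\quad w=t_0=\eta^3,\quad T=2t_0 .
$$
In this section $Q=0$. A number $\delta\in(0,w)$ will be chosen in Lemma 6. The constants $c$ and $C$ do not depend on it, except in the proof of (B).

Let $\ell_0=1$ and $\ell_{k+1}=\ell_k-g_k$. Define reference orbits on $[0,T]$ by
$$
\ddot R_k=A_k(R_k),\qquad A_k(r)=\frac{\ell_k}{r^3}+\frac{M_{k+1}}{r^2},
$$
with $R_0(0)=1$, $\dot R_0(0)=0$ and
$$
R_{k+1}(t_{k+1})=R_k(t_{k+1})+\Gamma d_k,\qquad \dot R_{k+1}(t_{k+1})=\dot R_k(t_{k+1}).
$$
So consecutive reference orbits overlap slightly.

The difference $G_k=R_k-R_{k+1}$ satisfies
$$
\ddot G_k=g_kR_k^{-3}+m_{k+1}R_k^{-2}+O(|G_k|).
$$
Inductively, $|G_k|\le Cg_kt_0^2$ and $|R_k-1|\le Ct_0^2$. Thus $\ddot G_k=g_k(1+O(\eta))$. With $s=t/t_k$ this gives
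$$
G_k/d_k=\big(\tfrac12+O(\eta)\big)(s-\tau)^2-\Gamma. \tag{14}
$$

For a particle of shell $k$ put $e=(r-R_k)/d_k$. Primes denote derivatives with respect to $s$. At time $0$ we distribute the mass $m_k$ according to a smooth product probability density in the variables $(e,e',\theta)$, the same for all $k$, such that:

- $e\in[0,w]$, with marginal density at most $2/w$;
- $|e'|\le\delta$ and $|\theta|\le\delta$.

Let $a$ be the initial value of $P$. This label is uniformly distributed in $[0,1]$. The angular momentum is defined by
$$
\ell=\ell_k+g_k(\theta-\eta a).
$$
While (4) is valid, equation (3) becomes
$$
e''=\frac{A_k(r)-A_k(R_k)}{g_k}+\eta\,\frac{P-a}{r^2}+\eta a\Big(\frac1{r^2}-\frac1{r^3}\Big)+\frac{\Phi}{r^2}+\frac{\theta}{r^3}, \tag{15}
$$
where
$$
\Phi=\eta\big(\mu^{-1}Q_{\rm out}-\mu Q_{\rm in}\big).
$$
Notice that $\Phi$ is a non-decreasing function of $r$, and that the first term in (15) is $O(t_k^2|e|)$.

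**Lemma 5.** *The truncated systems have solutions on $[0,T]$, and*
$$
|e|\le C\eta(1+s)^2,\qquad |e'|\le C\eta(1+s). \tag{16}
$$
*Non-consecutive shells never meet. Shells $k$ and $k+1$ can meet only when $s=t/t_k$ lies in an interval $I=\{|s-\tau|\le C\sqrt\eta\}$.*

*Proof.* Suppose that $|e|\le\sqrt\eta\,(1+s)^2$ for all shells up to some time. The particles of shell $j\ge k$ are then within $\sqrt\eta\,d_k(1+t/t_k)^2$ of $R_j$. For $j\ge k+2$, (14) gives
$$
(R_k-R_j)/d_k\ge\tfrac13(s-\tau)^2+\tfrac\mu3(s-\tau^2)^2-C\Gamma\ge c(1+s)^2 .
$$
So non-consecutive shells are apart, and (15) yields $|e''|\le C\eta$. This implies (16), which then holds on $[0,T]$ by continuity. The last assertion follows from (14) and (16). ∎

Again (A) follows. The change of variables from $(e,e',\theta)$ to $(r,u,\ell)$ has Jacobian $g_k^3t_k^3$. Hence, with constants depending on $\eta$ and $\delta$,
$$
\|f_k^0\|_\infty\le Cg_k^{-2}t_k^{-3},\qquad \|f_k^0\|_p^p\le Cg_k^{3-2p}t_k^{3-3p}.
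$$
By (16), at any time $u$ and $\ell$ range over intervals of length at most $Cg_k$. Thus $\|\rho_k\|_\infty\le Ct_k^{-3}$ and $\|\rho_k\|_q^q\le Cg_kt_k^{3-3q}$. So (13) gives (B).

The role of the Main Lemma is now played by the following statement.

**Lemma 6.** *If $\delta$ is small enough in terms of $\eta$, then every particle of shell $k$ satisfies*
$$
e(s)=\int_0^s(s-\sigma)\,\frac{\Phi}{r^2}\,d\sigma+O(w),\qquad 0\le s\le2. \tag{17}
$$

*Proof.* Let $\beta(s)$ be the supremum of $|P-a|$ over the shell. Take two particles with labels $a<\tilde a$, and set $D=\tilde e-e$. Then $D(0)\ge\frac w2(\tilde a-a)$ and $|D'(0)|\le2\delta$.

Subtract the two equations (15). We use that $\Phi$ is monotone in $r$, that $|r-1|\le Ct_0^2$, and that $\tilde r-r=d_kD$ with $d_k\le t_0^2$. As long as $D\ge0$, we find
$$
D''+Ct_0^2D\ge-Ct_0^2(\tilde a-a)-C(\beta+\delta).
$$
The Green function of the operator on the left is non-negative on $[0,2]$. Since $t_0^2=w^2$, it follows that
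$$
D(s)\ge\frac w8(\tilde a-a)-C\Big(\delta+\int_0^s\beta\Big).
$$
So two particles keep their order up to time $s$ whenever their labels differ by more than $Cw^{-1}(\delta+\int_0^s\beta)$. The labels are uniformly distributed, and therefore
$$
\beta(s)\le\frac Cw\Big(\delta+\int_0^s\beta\Big).
$$
By Gronwall's inequality, $\beta\le C\delta w^{-1}\exp(2C/w)$ on $[0,2]$. Choose $\delta$ so that this is at most $w$. Then (15) reads $e''=\Phi/r^2+O(w)$, which gives (17). ∎

Call the encounter of shells $k$ and $k+1$ *encounter $k$*. It is a *miss* if the two shells never meet. It is a *hit* if all of shell $k+1$ lies outside all of shell $k$ whenever $|t/t_k-\tau|\le\sqrt\Gamma$. Encounter $K$ counts as a miss, since $Q=0$.

**Lemma 7.** *Let $0\le k<K$. If encounter $k+1$ is a miss, then encounter $k$ is a hit. If encounter $k+1$ is a hit, then encounter $k$ is a miss.*

*Proof.* For particles of shells $k$ and $k+1$, with $s=t/t_k$, we have
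$$
(r_k-r_{k+1})/d_k=G_k/d_k+e_k(s)-\mu\tau^2e_{k+1}(s/\tau). \tag{18}
$$

Suppose that encounter $k+1$ is a miss. Then $\Phi\ge0$ for shell $k+1$, and (17) gives $e_{k+1}\ge-Cw$. For shell $k$ we have $\Phi\le0$ when $s\le1/2$, so $e_k\le Cw$ there. If $|s-\tau|\le\sqrt\Gamma$, then by (14) the expression (18) is at most $-\Gamma/3+Cw<0$. So encounter $k$ is a hit.

Suppose now that encounter $k+1$ is a hit, and that shells $k$ and $k+1$ first meet at $s_*\in I$. Up to that time $\Phi=0$ for shell $k$, so $e_k(s_*)\ge-Cw$. For shell $k+1$ we have $\Phi\le0$ up to that time, and $\Phi=-\eta\mu$ on an interval of length $2\sqrt\Gamma$ centred at $\tau$. By (17),
$$
e_{k+1}(s_*/\tau)\le-c\,\eta\sqrt\Gamma+Cw .
$$
Thus at time $s_*$ the expression (18) is at least $-\eta^{5/2}+c\,\eta^{9/4}-C\eta^3>0$, for every pair of particles. This is a contradiction. ∎

Take $K$ even in the first sequence of truncated systems and $K$ odd in the second. By Lemma 7, each encounter is a hit in one sequence and a miss in the other. By (17), at time $t_k/2$ we have $|\langle e\rangle|\le C\eta^3$ after a miss and $\langle e\rangle\le-c\,\eta^{9/4}$ after a hit. This proves (C).

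## 6. Passage to the limit

Take either sign of $\gamma$ and either of the two sequences in (C). Let $f_k^K$ denote the shells, and $E^K$ the field they generate, not counting the central mass.

By (B) and the Calderón–Zygmund theorem, $E^K$ is bounded in $L^\infty_tW^{1,q}_{\rm loc}$. The current $j=\int vf\,dv$ satisfies $|j|\le C\rho$ by (A). So the continuity equation shows that $\partial_tE^K$ is bounded in $L^\infty_tL^q$. Since $q>3$, a subsequence of $E^K$ converges locally uniformly to a bounded field $E$.

Fix $k$. The functions $f_k^K$ are bounded and their time derivatives are bounded in $W^{-1,\infty}$. After a diagonal extraction they converge weakly-$*$, uniformly in $t$, to a function $f_k$. By (A), the force of the central mass tends to zero uniformly on shell $k$. The force involving $Q$ does not act on this shell when $K>k$. Hence
$$
\partial_tf_k+v\cdot\nabla_xf_k+E\cdot\nabla_vf_k=0,\qquad f_k(0)=f_k^0 .
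$$

By (B), the series $f=\sum_kf_k$ converges in $L^\infty_tL^p$, and the densities converge in $L^\infty_tL^q$ with tails which are small uniformly in $K$. It follows that $E$ is the field generated by $f$. Thus $f$ is a compactly supported, spherically symmetric solution of (1), with datum $\sum_kf_k^0$.

We use the theorem of DiPerna and Lions [DL2] in the following form. A bounded, compactly supported solution of a transport equation, with a divergence-free field in $L^1_tW^{1,1}_{\rm loc}$, is continuous in time with values in $L^p$ and has constant $L^p$ norm. This applies to each $f_k$. The shells have disjoint supports, so $f$ has the same two properties.

The kinetic energy has derivative $\int E\cdot j$. Since $\rho$ and $j$ are compactly supported and lie in $L^\infty_tL^2$, the continuity equation shows that the potential energy
$$
\frac\gamma2\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy
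$$
has derivative $-\int E\cdot j$. So the energy is conserved.

Finally, by (A), $f_k$ is the restriction of $f$ to a fixed interval of values of $\ell$. Its mean radius is therefore determined by $f(t)$, and is the limit of the mean radii of the $f_k^K$. By (C), the two solutions differ at each of the times $t_k/2$. These times tend to zero, and the Theorem is proved. ∎

## 7. Final comments

Our data are unbounded, and the construction cannot avoid this. In the attractive case the first condition in (5) fails for $p\ge2$, whatever the value of $\nu$. Uniqueness for finite energy data in $L^1\cap L^\infty$ therefore remains open.

In the repulsive case the restriction $p<3/2$ comes from placing all the shells near one sphere. We do not know whether it can be relaxed to $p<2$.

The initial datum depends on $q$. There is thus still a gap between the logarithmic singularities allowed in [Mi], [HM] and [CISS] and the power singularities used here. It would be interesting to find the exact threshold.
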